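\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\ba}{\mathbf a}

\title{A uniform lower bound for the critical zeros of\\ linear combinations of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a real linear combination $F$ of $N$ normalised Dirichlet $L$-functions of conductor $q$ and equal parity. Refining a theorem of Selberg, Dousselin showed that a proportion $\gg 1/(N\log N)$ of the zeros of a fixed $F$ are on the critical line. We remove the dependence on $F$. It has $\gg T\log T$ critical zeros with ordinates in $[T,2T]$ for all large $T\ge q^{2+\eps}$, uniformly in $N$, $q$ and the coefficients. This fails when $T$ is comparable to $q$. We also obtain the correct order of magnitude in intervals of length $T^{27/82+\eps}$.
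\end{abstract}

\section{Introduction}

\subsection{Critical zeros of a single $L$-function}
We call a zero \emph{critical} if its real part is $1/2$. In 1942 Selberg \cite{Se42} used a mollifier to show that $\zeta(s)$ has $\gg H\log T$ critical zeros with ordinates in $[T,T+H]$ when $H\ge T^{1/2+\eps}$. This is a positive proportion of all the zeros in that range. Karatsuba \cite{Ka84} extended the result to $H\ge T^{27/82+\eps}$.

In long intervals the proportion was raised to $1/3$ by Levinson \cite{Le} and to $2/5$ by Conrey \cite{Co}. In 2026 a pair correlation argument, found by Claude and presented by Alp\"oge and Furman \cite{AF}, gave more than $2/3$ for $\zeta(s)$ and for any fixed Dirichlet $L$-function. Lamzouri \cite{La1} found a second proof.

\subsection{The case of linear combinations}
Let $q\ge3$ and $\mathfrak a\in\{0,1\}$, and let $\chi_1,\dots,\chi_N$ be distinct primitive characters modulo $q$ with $\chi_j(-1)=(-1)^{\mathfrak a}$. Choose $\omega_j$ with $\omega_j^2=i^{\mathfrak a}\overline{\mathfrak g(\chi_j)}/\sqrt q$, where $\mathfrak g$ is the Gauss sum. We study
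\begin{equation}\label{F}
F(s)=\sum_{j=1}^Nc_j\omega_jL(s,\chi_j),\qquad c_j\in\R\setminus\{0\}.
\end{equation}
Such a function has a functional equation but in general no Euler product. The Davenport--Heilbronn function is the classical example. Let $N(T,F)$ count the zeros of $F$ with ordinate in $(0,T]$, and let $N_0(T,F)$ count the critical ones. For fixed $F$ one has $N(T,F)\sim\frac T{2\pi}\log T$. Put
\[
\kappa_F=\liminf_{T\to\infty}\frac{N_0(2T,F)-N_0(T,F)}{N(2T,F)-N(T,F)}.
\]

Montgomery's conjecture that $\kappa_F=1$ was proved by Bombieri and Hejhal \cite{BH} under the Generalized Riemann Hypothesis and a spacing hypothesis. Unconditionally, Karatsuba \cite{Ka90} found $H(\log T)^{1/2-\eps}$ critical zeros of the Davenport--Heilbronn function in intervals of length $H=T^{27/82+\eps}$; see \cite{RKA} for later work on short intervals. Selberg \cite{Se98} proved $\kappa_F\gg N^{-2}$ and announced $\kappa_F\gg1/(N\log N)$. Dousselin \cite{Do} established the latter bound, with the constant $2.16\times10^{-6}$ for large $N$. For $N=2$, Lamzouri \cite{La2} recently obtained $\kappa_F\ge0.31$.

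These bounds for $\kappa_F$ rest on Selberg's central limit theorem, which shows that near most points one term of \eqref{F} dominates the others. The function $F$ is fixed while $T\to\infty$. We use neither the central limit theorem nor a dominant term, and our bound does not depend on $F$.

\begin{theorem}\label{main}
For every $\eps>0$ there are $c>0$ and $T_0$, depending only on $\eps$, with the following property. Let $F$ be any function of the form \eqref{F}, and put $Q=\min\{q,\,Nq^{1/2},\,N^2q^{3/8}\}$. If $T\ge T_0$ and
\begin{equation}\label{range}
T^\eps\min\bigl\{\sqrt{qT}+Q^2,\ q^2T^{27/82}\bigr\}\le H\le T,
\end{equation}
then $F(1/2+it)$ has at least $cH\log T$ distinct zeros of odd order with $T<t<T+H$.
\end{theorem}

Applying this with a smaller value of $\eps$ gives the following special cases.

\begin{corollary}\label{cor}
There is an absolute constant $c_0>0$ such that $\kappa_F\ge c_0$ for every $F$. Moreover, for $T\ge T_0(\eps)$ one has
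\[
N_0(T+H,F)-N_0(T,F)\gg_\eps H\log T,
\]
uniformly in $F$, in each of the following cases:
\begin{enumerate}
\item[(i)] $H=T\ge q^{2+\eps}$, with $N$ arbitrary;
\item[(ii)] $H=T\ge q^{1+\eps}$, with $N\le q^{1/16}$;
\item[(iii)] $T^{27/82+\eps}\le H\le T$ and $q\le T^{\eps/4}$, with $N$ arbitrary.
\end{enumerate}
\end{corollary}

In (i) the number of $L$-functions may be almost as large as $\sqrt T$. Case (iii) gives every $F$ the full strength of Karatsuba's theorem on $\zeta(s)$. Our second theorem shows that a uniform result must have a restricted range, and that its constant cannot be as good as the one known for a single $L$-function.

\begin{theorem}\label{examples}
\begin{enumerate}
\item[(a)] For every large prime $q$ and either parity, some $F$ of the form \eqref{F} has no critical zero with ordinate in $[T,2T]$, where $T=q/100$.
\item[(b)] For every large $T$ there is an $F$ of the form \eqref{F}, with $q\le2(\log T)^{10}$, such that $N(2T,F)-N(T,F)\sim\frac T{2\pi}\log T$ and
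\[
N_0(2T,F)-N_0(T,F)\le\Bigl(\frac1{\sqrt3}+o(1)\Bigr)\frac T{2\pi}\log T.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
By (b), the uniform version of Montgomery's conjecture is false, even with $2/3$ in place of $1$. By (a), the exponent $2$ in Corollary \ref{cor}(i) cannot be lowered below $1$. We have not been able to decide whether (ii) holds for all $N$.
\end{remark}

\begin{remark}
The constant $c_0$ is effective but very small, and we do not compute it. As a bound for $\kappa_F$ it improves on \cite{Do} when $N$ is large, and it does not compete with the known numerical values for small $N$. We also keep to a common modulus, whereas the argument of \cite{Do} allows several.
\end{remark}

\section{Notation and outline of the proof}
Until Section \ref{sec:ex} we fix $\eps$, assume \eqref{range}, and take $T$ large in terms of $\eps$. Implied constants may depend on $\eps$, and on nothing else unless this is indicated. We write $e(x)=e^{2\pi ix}$ and set
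\[
y=T^{\eps/100},\qquad Y=Qy^{30}.
\]
Since $Q\le q$, the hypothesis \eqref{range} implies $\eps<1$ and
\begin{equation}\label{basic}
q\le T,\qquad H\ge T^{1/4},\qquad Q^2y^{100}\le H\le T.
\end{equation}

We normalise $\sum c_j^2=1$ and put $f(n)=\sum_jc_j\omega_j\chi_j(n)$. Then $f$ has period $q$ and mean zero, and $\sum_{n\le q}|f(n)|^2\le q$. Partial summation gives
\begin{equation}\label{trunc}
F(\tfrac12+it)=\sum_{n\le T^{10}}f(n)n^{-1/2-it}+O(T^{-3})\qquad(T\le t\le2T).
\end{equation}
Let $\vartheta(t)=\frac t2\log\frac q\pi+\Im\log\Gamma(\frac14+\frac{\mathfrak a+it}2)$. By the functional equation, each $\omega_je^{i\vartheta(t)}L(\frac12+it,\chi_j)$ is real. Hence so is
\[
Z(t)=e^{i\vartheta(t)}F(\tfrac12+it).
\]
This function is not identically zero, and its sign changes are the zeros that we wish to count. On $[T,2T]$, Stirling's formula gives
\begin{equation}\label{stirling}
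|\vartheta'(t)-\log\sqrt{qT}|\le1,\qquad \vartheta^{(k)}(t)\ll_kT^{1-k}\quad(k\ge2).
\end{equation}

Let $\theta_p$, for $p$ prime, be independent and uniform on $\R/2\pi\mathbb Z$. We write $\E$ and $\|\cdot\|_k$ for the corresponding expectation and norms, and $\partial_p=\partial/\partial\theta_p$. All our functions involve finitely many $\theta_p$. For a positive rational $\rho=\prod p^{\nu_p(\rho)}$, put $X(\rho)=\exp(i\sum\nu_p(\rho)\theta_p)$. The \emph{height} of $\rho$ is $\prod p^{|\nu_p(\rho)|}$. A \emph{polynomial} is a finite sum $g=\sum\hat g(\rho)X(\rho)$, and its \emph{indices} are the $\rho$ with $\hat g(\rho)\neq0$. We set
\[
g(t)=\sum_\rho\hat g(\rho)\rho^{-it},\qquad g_{A,B}=\sum_{A<\rho\le B}\hat g(\rho)X(\rho).
\]
Thus $g(t)$ is the value of $g$ at $\theta_p=-t\log p$.

Given a polynomial $W$, which will be our mollifier, and a number $0<\delta\le\eps/2600$, we define
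\[
G=W\sum_{n\le T^{10}}\frac{f(n)X(n)}{\sqrt n},\qquad
G^\sharp=G_{Yy^{-6},\,Yy^6},\qquad
G^\flat=G_{\sqrt{qT}\,T^{-14\delta},\ \sqrt{qT}\,T^{14\delta}}.
\]
Note that $T^{26\delta}\le y$. By \eqref{stirling}, $G^\flat$ accounts for the slowly oscillating part of $W(t)Z(t)$. The following estimates are the core of the paper.

\begin{theorem}\label{key}
There are polynomials $W$ and $\Psi$ with the following properties. We have $W\ge0$, $\sum|\hat W(\rho)|\le y^2$ and $\sum|\hat\Psi(\rho)|\le T$. The indices of $\Psi$ lie in $[Yy^{-2},Yy^2]$, and
\begin{equation}\label{sharp}
\int_T^{T+H}\bigl(|G^\sharp(t)|^2+|\Psi(t)|^4\bigr)dt\ll H,\qquad
\Bigl|\int_T^{T+H}G^\sharp(t)\overline{\Psi(t)}\,dt\Bigr|\ge\frac H6.
\end{equation}
If $T$ is large in terms of $\eps$ and $\delta$, then also
\begin{equation}\label{flat}
\int_T^{T+H}|G^\flat(t)|^2dt\ll\delta H.
\end{equation}
\end{theorem}

If $Z$ had few sign changes, we could multiply $WZ$ by a slowly oscillating function $\Pi$, of modulus mostly close to $1$, and obtain a non-negative product. The integral of this product would be small by \eqref{flat} and large by \eqref{sharp}. This is a quantitative form of the Sturm--Hurwitz principle that a spectral gap forces oscillation; see \cite{EN} for its history. We need no estimate for the rest of $G$, which may be as large as a power of $q$.

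The main difficulty is to find $W$. If $P_j$ is a short Euler product for $L(s,\chi_j)$, we take $W$ close to $(\sum c_j^2|P_j|^2)^{-1/2}$. This function does not factor over primes. However, its logarithmic derivative in $\theta_p$ is $O(p^{-1/2})$ for every $N$ and all $c_j$, and Lemma \ref{operator} shows that this property is enough.

\section{How to detect sign changes}
Here we deduce Theorem \ref{main} from Theorem \ref{key}. We first build $\Pi$ from a Christoffel--Darboux kernel.

\begin{lemma}\label{sign}
Let $\sigma:\R/\mathbb Z\to\{\pm1\}$ be a step function with $2m$ jumps. Let $0<\delta<1/2$, and let $n\ge\delta^{-4}(m+1)$ be an integer. There is a real trigonometric polynomial $\Pi_0$ of degree at most $2n$ such that
\[
\sigma\Pi_0\ge0,\qquad|\Pi_0|\le4,\qquad\int_0^1\bigl||\Pi_0(x)|-1\bigr|\,dx\ll\delta.
\]
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_{2m}$ be the jumps and put $P(x)=\pm\prod_i\sin\pi(x-x_i)$, with the sign chosen so that $\sigma P\ge0$. This is a trigonometric polynomial of degree $m$. Let $e_1,\dots,e_n$ be an orthonormal basis, in $L^2(|P|\,dx)$, of the span of the $e(kx)$ with $0\le k<n$. Define
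\[
\Pi_0=\frac Pn\sum_{i=1}^n|e_i|^2.
\]
It has the required degree and sign, and $\int|\Pi_0|=1$.

Fix $x_0$. Let $R$ be the unit vector proportional to $\sum\overline{e_i(x_0)}e_i$, and put $g=P|R|^2$. Then $g(x_0)=n\Pi_0(x_0)$, $\int|g|=1$, and $g$ has degree less than $n+m$. Its Fourier coefficients are at most $1$ in modulus, so $|g|\le4n$. This proves $|\Pi_0|\le4$.

Now suppose that $x_0$ is at distance more than $\delta^{-3}/n$ from every jump. Put $k=\lceil\delta n\rceil$, $M=n+m+k$ and $\ell(x)=(\sin\pi kx)^2/(k\sin\pi x)^2$. As $g(x_0+x)\ell(x)$ has degree less than $M$ and $0\le\ell\le1$, we have
\[
\Bigl|\sum_{-M/2<j\le M/2}g(x_0+j/M)\ell(j/M)\Bigr|=M\Bigl|\int_0^1g(x_0+x)\ell(x)\,dx\Bigr|\le M.
\]
The terms with $|j|\le\delta^{-3}$ all have the same sign, and the term $j=0$ is $g(x_0)$. The others total $O(\delta n)$, because $\ell(j/M)\ll(\delta j)^{-2}$. Hence $|\Pi_0(x_0)|\le1+O(\delta)$.

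The excluded points $x_0$ have measure at most $4\delta$. So the positive part of $|\Pi_0|-1$ has integral $O(\delta)$. Since $|\Pi_0|-1$ has mean zero, the same holds for its negative part.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\delta$ be small in terms of $\eps$, and let $T$ be large in terms of both. Suppose that $Z$ has at most $\delta^5H\log T$ sign changes in $(T,T+H)$.

Apply Lemma \ref{sign} to the sign of $Z(T+Hx)$, extended periodically from $0<x<1$, with $n=\lceil\delta H\log T\rceil$. This is allowed since $2m\le\delta^5H\log T+1$. Put $\Pi(t)=\Pi_0((t-T)/H)$. It is a combination of exponentials $e^{i\lambda t}$ with $|\lambda|\le13\delta\log T$.

Let $\Phi(t)=\Phi_0((t-T)/H)$, where $\Phi_0$ is a smooth function depending only on $\delta$, with $\mathbf 1_{[\delta,1-\delta]}\le\Phi_0\le\mathbf 1_{[0,1]}$. Consider
\[
I=\int e^{i\vartheta(t)}G(t)\Pi(t)\Phi(t)\,dt,\qquad J=\int|G(t)\Pi(t)|\Phi(t)\,dt.
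\]
By \eqref{trunc} we have $e^{i\vartheta}G=WZ+O(T^{-2})$. Since $WZ\Pi\Phi\ge0$, it follows that $J=|I|+O(1)$. For use below, the absolute values of the coefficients of $G$ sum to at most $T^6$, and those of $\Pi$ or $\Pi^2$ to at most $T^2$.

\emph{Upper bound for $I$.} Let $\rho$ be an index of $G-G^\flat$ and let $|\lambda|\le13\delta\log T$. Then $|\vartheta'(t)-\log\rho+\lambda|\ge1$ on the support of $\Phi$. By \eqref{stirling} and repeated integration by parts,
\[
\int e^{i\vartheta(t)}\rho^{-it}e^{i\lambda t}\Phi(t)\,dt\ll_{k,\delta}H^{1-k}
\]
for every $k$. So $G-G^\flat$ contributes $O(1)$ to $I$. The Cauchy--Schwarz inequality and \eqref{flat} now give
\begin{equation}\label{Jsmall}
J\ll\sqrt\delta\,H.
\end{equation}

\emph{Lower bound for $J$.} Fix a smooth $\psi$ with $\mathbf 1_{[-3,3]}\le\psi\le\mathbf 1_{[-4,4]}$. Let $\cK$ be the convolution operator on $\R$ that multiplies $e^{-i\lambda t}$ by $\psi((\lambda-\log Y)/\log y)$. It is self-adjoint, and its kernel has $L^1$ norm $O(1)$. Thus $G^*=\cK(G\Pi^2\Phi)$ satisfies $\int_\R|G^*|\ll J$.

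The Fourier transform of $\Phi$ at $\xi$ is $O_{k,\delta}(H(H|\xi|)^{-k})$. So, up to an error $O(T^{-20})$ in $L^2(\R)$, the operator $\cK$ annihilates $e^{-i\lambda t}\Phi$ when $|\lambda-\log Y|\ge5\log y$, and fixes it when $|\lambda-\log Y|\le2\log y$. The frequencies of $\Pi^2$ are at most $\log y$ in modulus. Therefore, up to errors $O(T^{-10})$ in $L^2(\R)$,
\[
G^*=\cK(G^\sharp\Pi^2\Phi)\qquad\text{and}\qquad\cK(\Psi\Phi)=\Psi\Phi.
\]
Using \eqref{sharp}, we deduce that $\int_\R|G^*|^2\ll H$ and
\[
\int G^*\overline\Psi\Phi\,dt=\int G^\sharp\overline\Psi\,\Pi^2\Phi^2\,dt+O(1).
\]
Lemma \ref{sign} gives $\int_T^{T+H}|1-\Pi^2\Phi^2|^4dt\ll\delta H$. By H\"older's inequality and \eqref{sharp}, the right-hand side above therefore has modulus at least $H/6-O(\delta^{1/4}H)\ge H/7$. A second use of H\"older's inequality gives
\[
\frac H7\le\Bigl(\int|G^*|\Bigr)^{1/2}\Bigl(\int|G^*|^2\Bigr)^{1/4}\Bigl(\int|\Psi\Phi|^4\Bigr)^{1/4}\ll\sqrt{JH}.
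\]
Hence $J\gg H$, with a constant independent of $\delta$. This contradicts \eqref{Jsmall} if $\delta$ is small enough in terms of $\eps$. The theorem follows with $c=\delta^5$.
\end{proof}

\section{Preliminary results}
Our first lemma approximates a function of the primes up to $z$ by a polynomial of height $z^{O(1)}$. As in \cite{Ha1,RS}, we split the primes into blocks and allow higher degrees for smaller primes. Within a block we combine complex interpolation with a conformal map, a device used for tail spaces by Mendel and Naor \cite{MN} and by Eskenazis and Ivanisvili \cite{EI}. The weighted estimate for the heat flow follows Davies's method \cite{Da}.

\begin{lemma}\label{operator}
There is an absolute constant $K$ with the following property. For every $z\ge2$ there is an operator $\cS X(\rho)=s(\rho)X(\rho)$, where $s(\rho)=s(1/\rho)$ is real, depends only on $\prod_{p\le z}p^{\nu_p(\rho)}$, and vanishes unless this number has height at most $z^K$. For smooth $g$ and $U$ it satisfies:
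\begin{enumerate}
\item[(i)] $\|\cS g\|_4\le2\|g\|_4$;
\item[(ii)] $\|\cS g-g\|_2\le10^{-3}$, if $\|g\|_2\le1$ and $\|\partial_pg\|_2\le8/\sqrt p$ for $p\le z$;
\item[(iii)] $\|(\cS U)/U-1\|_4\le10^{-3}$, if $U>0$ and $|\partial_p\log U|\le2/\sqrt p$ for $p\le z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Implied constants in this proof are absolute. For $1\le i\le\lceil z\rceil$, let $\mathcal P_i$ be the set of primes in $(z^{2^{-i}},z^{2^{1-i}}]$. By Mertens' theorem, $\sum_{p\in\mathcal P_i}1/p\ll1$. Define
\[
n_i(\rho)=\sum_{p\in\mathcal P_i}\nu_p(\rho)^2,\qquad\cT_i(w)X(\rho)=w^{n_i(\rho)}X(\rho).
\]

\emph{Construction.} For $|w|\le1$ the operator $\cT_i(w)$ is a contraction on $L^2$. For $-1<w<1$ it is convolution with a probability measure, hence a contraction on $L^\infty$. Indeed, the measure is a heat kernel if $w>0$, Haar measure if $w=0$, and a translated heat kernel if $w<0$.

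We have $|\tanh\zeta|\le1$ for $|\Im\zeta|\le\pi/4$. Apply Stein's interpolation theorem \cite{St} in the strips $0\le\pm\Im\zeta\le\pi/4$. It shows that $\cT_i(\tanh\zeta)$ is a contraction on $L^{\pi/(2|\Im\zeta|)}$. If $|\Im\zeta|\le\pi/16$, it is therefore a contraction on $L^k$ for $2\le k\le8$. All operator norms below refer to these spaces.

Put $w(v)=\tanh(\frac14\operatorname{artanh}v)$ for $|v|<1$. Then $\cT_i(w(v))$ is a contraction, and we expand it as
\[
\cT_i(w(v))=\sum_{n\ge0}\mathcal A_{i,n}v^n.
\]
By Cauchy's formula each $\mathcal A_{i,n}$ has norm at most $1$. It multiplies $X(\rho)$ by the coefficient of $v^n$ in $w(v)^{n_i(\rho)}$. This coefficient is real, and it vanishes if $n_i(\rho)>n$.

Let $0<\tau<1$ be a small absolute constant. Put $\tau_i=\tau/i^2$ and $\cT_i=\cT_i(e^{-\tau_i})$. Define $v_i\in(0,1)$ by $w(v_i)=e^{-\tau_i}$. Then
\[
\frac{1-v_i}{1+v_i}=\Bigl(\frac{1-e^{-\tau_i}}{1+e^{-\tau_i}}\Bigr)^4\gg\tau^4i^{-8}.
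\]
So there is $d_i\ll_\tau i^{10}$ for which $\cS_i=\sum_{n\le d_i}\mathcal A_{i,n}v_i^n$ satisfies $\|\cS_i-\cT_i\|\le\tau e^{-i^2}$.

We take $\cS=\prod\cS_i$, and write $\cT=\prod\cT_i$. The height condition holds for any $K\ge\sum_i2^{1-i}d_i$, and this sum is bounded independently of $z$. Every partial product of the $\cS_i$ has norm at most $\exp(\sum e^{-i^2})\le2$, which proves (i). Furthermore
\begin{equation}\label{tele}
\cS-\cT=\sum_i\mathcal E_i\cT_{>i},\qquad\mathcal E_i=\cS_1\cdots\cS_{i-1}(\cS_i-\cT_i),\qquad\cT_{>i}=\prod_{l>i}\cT_l,
\end{equation}
with $\|\mathcal E_i\|\le2\tau e^{-i^2}$.

\emph{Proof of (ii).} Write $\tau(p)=\tau_i$ for $p\in\mathcal P_i$, so that $\sum_{p\le z}\tau(p)/p\ll\tau$. Parseval's identity and the inequality $(1-e^{-x})^2\le x$ give
\[
\|\cT g-g\|_2^2\le\sum_{p\le z}\tau(p)\|\partial_pg\|_2^2\ll\tau.
\]
As $\|\cS-\cT\|\ll\tau$, this proves (ii) for small $\tau$.

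\emph{Proof of (iii).} Fix $i\ge0$. We have $\cT_{>i}=e^{\mathcal D}$ with $\mathcal D=\sum\tau(p)\partial_p^2$, the sum being over the blocks after the $i$th. Let $h=\pm16\log U$ and $g_r=e^{-h}e^{r\mathcal D}(e^h)$ for $r\ge0$. Integration by parts gives
\begin{align*}
\frac12\frac d{dr}\|g_r\|_2^2&=-\sum\tau(p)\E\bigl[\partial_p(e^{-h}g_r)\,\partial_p(e^hg_r)\bigr]\\
&=\sum\tau(p)\E\bigl[(\partial_ph)^2g_r^2-(\partial_pg_r)^2\bigr]\le C\tau\|g_r\|_2^2
\end{align*}
with $C$ absolute. Since $g_0=1$, we get $\E g_1\le e^{C\tau}$. By Jensen's inequality, $x=(\cT_{>i}U)/U$ satisfies $x^{\pm16}\le g_1$, with the same sign as in $h$. Also $|x-1|^{16}\le x^{16}+x^{-16}-2$ for all $x>0$. Hence
\begin{equation}\label{heat}
\|(\cT_{>i}U)/U-1\|_{16}\ll\tau^{1/16}.
\end{equation}

Now let $i\ge1$. The operator $\mathcal E_i$ acts only on the variables in the first $i$ blocks. Freeze the other variables, and use a star for expectations and norms in those that remain. Changing $\theta_p$ changes $\log U$ by $O(p^{-1/2})$, and $\sum1/p\ll i$ over the first $i$ blocks. The Azuma--Hoeffding bound for exponential moments therefore gives
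\[
\|U^{\pm1}\|_{16}^*\le\exp\bigl(\pm\E^*\log U+O(i)\bigr).
\]
Two applications of H\"older's inequality yield
\[
\|U^{-1}\mathcal E_i\cT_{>i}U\|_4^*\le2\tau e^{-i^2}\|U^{-1}\|_8^*\,\|\cT_{>i}U\|_8^*\le2\tau e^{-i^2+O(i)}\|(\cT_{>i}U)/U\|_{16}^*.
\]
Take the $L^4$ norm in the frozen variables, use \eqref{heat}, and sum over $i$. By \eqref{tele} we obtain $\|(\cS U-\cT U)/U\|_4\ll\tau$. Together with the case $i=0$ of \eqref{heat}, this proves (iii) for small $\tau$.
\end{proof}

From now on $K$ is a sufficiently large absolute constant for which Lemma \ref{operator} holds, and
\[
z=y^{1/(2K)},\qquad\Delta=\frac{\varphi(q)}q\prod_{p\le z,\ p\nmid q}\Bigl(1-\frac1p\Bigr).
\]
Since $q\le T$ has $O(1)$ prime factors above $z$, Mertens' theorem gives $1/2\le\Delta\log z\le3/5$. For $\ba\in\mathbb C^N$ we write $f_\ba=\sum a_j\chi_j$, and $|\ba|$ for the Euclidean norm.

\begin{lemma}\label{orth}
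For unit vectors $\ba,\ba'$ and $Q\le A\le B$,
\[
\sum_{A<n\le B}\frac{f_\ba(n)\overline{f_{\ba'}(n)}}n=\frac{\varphi(q)}q\langle\ba,\ba'\rangle\log\frac BA+O\Bigl(y\sqrt{Q/A}\Bigr).
\]
\end{lemma}

\begin{proof}
Put $E(x)=\sum_{n\le x}f_\ba(n)\overline{f_{\ba'}(n)}-x\langle\ba,\ba'\rangle\varphi(q)/q$. Orthogonality on complete periods and the Cauchy--Schwarz inequality on the last one give $|E(x)|\le2q$.

Alternatively, expand the product. The terms with equal characters contribute $O(y)$ to $E(x)$, by the divisor bound for $q$. For non-principal $\chi$ modulo $q$, the P\'olya--Vinogradov inequality and Burgess's bound \cite{Bu} give
\[
\sum_{n\le x}\chi(n)\ll q^{\eps/100}\min\{q^{1/2},\,x^{1/2}q^{3/16}\}.
\]
Since $\sum_{j,k}|a_ja_k'|\le N$, we conclude that
\[
E(x)\ll y\min\{q,\,Nq^{1/2},\,Nx^{1/2}q^{3/16}\}\le y\sqrt{Qx}\qquad(x\ge Q).
\]
Partial summation finishes the proof.
\end{proof}

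\begin{lemma}\label{sieve}
Let $\cR$ be the set of integers in $(Y,Yz]$ with no prime factor $p\le z$. For all $\ba\in\mathbb C^N$,
\[
\frac14|\ba|^2\le\sum_{r\in\cR}\frac{|f_\ba(r)|^2}r\le|\ba|^2.
\]
\end{lemma}

\begin{proof}
Let $|\ba|=1$. The non-negative sequence $|f_\ba(n)|^2/n$ is supported on integers coprime to $q$. For $d\le y$ coprime to $q$, Lemma \ref{orth} applied to $(a_j\chi_j(d))_j$ gives
\[
\sum_{Y<n\le Yz,\ d\mid n}\frac{|f_\ba(n)|^2}n=\frac1d\,\frac{\varphi(q)}q\log z+O(y^{-14}).
\]
We apply the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} in dimension $1$, with level $y=z^{2K}$. It shows that the sum over $\cR$ equals $(1+O(e^{-2K}))\Delta\log z+O(y^{-13})$, where the first implied constant is absolute. This suffices when $K$ is large.
\end{proof}

\section{The mollifier and a mean value theorem}
Define
\[
P_j=\prod_{p\le z}\Bigl(1-\frac{\chi_j(p)X(p)}{\sqrt p}\Bigr)^{-1},\qquad V=\sum_{j=1}^Nc_j^2|P_j|^2,\qquad W=\bigl(\cS(V^{-1/4})\bigr)^2.
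\]
Then $W\ge0$, and its indices have height at most $y$. They involve only primes $p\le z$ with $p\nmid q$, because $V$ depends only on those variables. We have
\begin{equation}\label{lip}
\Bigl|\frac{\partial_pP_j}{P_j}\Bigr|\le\frac1{\sqrt p-1}\le\frac4{\sqrt p},\qquad\text{hence}\qquad|\partial_p\log V|\le\frac8{\sqrt p}.
\end{equation}
So Lemma \ref{operator}(iii) applies to $U=V^{-1/4}$, and H\"older's inequality gives
\begin{equation}\label{WV}
\|W\sqrt V-1\|_2\le3\cdot10^{-3}.
\end{equation}
By convexity, $\E V^{-1}\le\sum c_j^2\E|P_j|^{-2}\ll\log z$. It follows that
\[
|\hat W(\rho)|\le\E W\le\|W\sqrt V\|_2(\E V^{-1})^{1/2}\ll\sqrt{\log z}.
\]
There are $O(y\log y)$ indices, so $\sum|\hat W(\rho)|\le y^2$, as Theorem \ref{key} requires.

The next lemma shows that the mean square of $G$ is spread evenly over the large indices.

\begin{lemma}\label{band}
If $Qy^{20}\le A\le B\le T^2$, then
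\[
\E|G_{A,B}|^2=\Delta\,\E[W^2V]\log\frac BA+O(y^{-1})\ll\frac{\log(B/A)}{\log T}+\frac1y.
\]
\end{lemma}

\begin{proof}
Given indices $\rho,\rho'$ of $W$, write $\rho/\rho'=u/v$ in lowest terms. Then $u,v\le y^2$ and $(uv,q)=1$. The solutions of $n\rho=n'\rho'$ are $n=vl$, $n'=ul$. The condition $n,n'\le T^{10}$ is automatic here, so
\[
\E|G_{A,B}|^2=\sum_{\rho,\rho'}\frac{\hat W(\rho)\overline{\hat W(\rho')}}{\sqrt{uv}}\sum_{A/(v\rho)<l\le B/(v\rho)}\frac{f(vl)\overline{f(ul)}}l.
\]
Since $v\rho\le y^3$, Lemma \ref{orth} evaluates the inner sum as
\[
\frac{\varphi(q)}q\log\frac BA\sum_jc_j^2\chi_j(v)\overline{\chi_j(u)}+O(y^{-7}).
\]
The errors total $O(y^{-3})$. On the other hand, expanding $P_j$ gives
\[
\E\bigl[X(u/v)|P_j|^2\bigr]=\frac{\chi_j(v)\overline{\chi_j(u)}}{\sqrt{uv}}\prod_{p\le z,\ p\nmid q}\Bigl(1-\frac1p\Bigr)^{-1}.
\]
Comparing the two expressions proves the formula. The upper bound follows from \eqref{WV}.
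\end{proof}

We pass from $\E$ to integrals over $t$ with the theorem of Montgomery and Vaughan \cite{MV}. It states that if the real numbers $\lambda$ are $\eta$-separated, then
\[
\int_T^{T+H}\Bigl|\sum a_\lambda e^{i\lambda t}\Bigr|^2dt=\bigl(H+O(1/\eta)\bigr)\sum|a_\lambda|^2.
\]
Suppose that the indices of $g$ and $h$ are at most $B$ and have denominators at most $D$. Their logarithms are then $1/(BD^2)$-separated, and polarisation gives
\begin{equation}\label{MV}
\int_T^{T+H}g(t)\overline{h(t)}\,dt=H\,\E[g\overline h]+O\bigl(BD^2\|g\|_2\|h\|_2\bigr).
\end{equation}

\section{Proof of \eqref{sharp}}
We condition on the small primes, as Harper does for random multiplicative functions \cite{Ha2}. Let $\E'$ denote the expectation over the $\theta_p$ with $p>z$. Put
\[
\ba=\Bigl(\frac{c_j\omega_jP_j}{\sqrt V}\Bigr)_{j\le N},\qquad\Psi_0=\sum_{r\in\cR}\frac{f_\ba(r)X(r)}{\sqrt r},\qquad\Psi=\cS\Psi_0.
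\]
The vector $\ba$ depends only on the small primes. It satisfies $|\ba|=1$, and $|\partial_p\ba|\le8/\sqrt p$ by \eqref{lip}. Lemma \ref{sieve} therefore gives
\begin{equation}\label{cond}
\tfrac14\le\E'|\Psi_0|^2\le1,\qquad\E'|\partial_p\Psi_0|^2\le64/p\quad(p\le z).
\end{equation}
A product of two elements of $\cR$ is at most $T$, by \eqref{basic}, so it has at most $2^{\log T/\log z}\ll1$ divisors. Applying the Cauchy--Schwarz inequality to the coefficients of $\Psi_0^2$, we get $\E'|\Psi_0|^4\ll(\E'|\Psi_0|^2)^2\le1$. Lemma \ref{operator} now yields
\begin{equation}\label{Psi}
\|\Psi\|_4\ll1,\qquad\|\Psi-\Psi_0\|_2\le10^{-3}.
\end{equation}

The indices of $\Psi$ have the form $r\rho$, where $r\in\cR$, and $\rho$ has height at most $y$ and involves only primes $p\le z$. They lie in $[Yy^{-2},Yy^2]$, and there are at most $Yy^3\le\sqrt T$ of them. In particular $\sum|\hat\Psi(\rho)|\le T$.

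Next, observe that
\[
\sqrt V\,\Psi_0=\sum_{r\in\cR}\ \sum_{p\mid m\Rightarrow p\le z}\frac{f(rm)X(rm)}{\sqrt{rm}}.
\]
Suppose that $r\rho$ is an index of $\Psi$, that $\rho'$ is an index of $W$, and that $n\rho'=r\rho$. Then $n=rm$, where $m\le y^2$ is an integer with no prime factor above $z$. So $G$ and $W\sqrt V\,\Psi_0$ have the same coefficients at the indices of $\Psi$, and
\[
\E[G^\sharp\overline\Psi]=\E[G\overline\Psi]=\E[W\sqrt V\,\Psi_0\overline\Psi].
\]
By \eqref{WV} and \eqref{cond} we have $\E[W\sqrt V|\Psi_0|^2]\ge0.24$ and $\|W\sqrt V\,\Psi_0\|_2\le2$. With \eqref{Psi}, this gives $|\E[G^\sharp\overline\Psi]|\ge1/5$. Lemma \ref{band} gives $\|G^\sharp\|_2\ll1$.

Finally, apply \eqref{MV} to the pairs $(G^\sharp,G^\sharp)$, $(G^\sharp,\Psi)$ and $(\Psi^2,\Psi^2)$. In each case we may take $BD^2\le Q^2y^{68}\le H/y$, by \eqref{basic}. This proves \eqref{sharp}.\qed

\section{Proof of \eqref{flat}}
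By \eqref{basic} we have $\sqrt{qT}\,T^{-14\delta}\ge Qy^{49}$. So Lemma \ref{band} gives $\E|G^\flat|^2\ll\delta$ for large $T$. If $H\ge T^\eps\sqrt{qT}$, then \eqref{flat} follows from \eqref{MV} with $B=y\sqrt{qT}$ and $D=y$.

By \eqref{range}, we may now assume that $H\ge q^2T^{27/82+\eps}$. As in Karatsuba's work \cite{Ka84}, we treat the off-diagonal terms as exponential sums. Fix a Schwartz function $\phi\ge\mathbf 1_{[0,1]}$ such that $\tilde\phi(\xi)=\int\phi(x)e^{i\xi x}dx$ is supported in $[-1,1]$. Then
\[
\frac1H\int_T^{T+H}|G^\flat(t)|^2dt\le\sum_{\rho,\rho',n,n'}\hat W(\rho)\overline{\hat W(\rho')}\frac{f(n)\overline{f(n')}}{\sqrt{nn'}}\Bigl(\frac{n'\rho'}{n\rho}\Bigr)^{iT}\tilde\phi\Bigl(H\log\frac{n'\rho'}{n\rho}\Bigr),
\]
where $n\rho$ and $n'\rho'$ lie in the range defining $G^\flat$. The terms with $n\rho=n'\rho'$ give $\tilde\phi(0)\E|G^\flat|^2\ll\delta$.

For the other terms, fix $\rho$ and $\rho'$, and write $\rho/\rho'=u/v$ as before. Restrict $n$ to a dyadic range $(x,2x]$ with $y^{-2}\le x/\sqrt{qT}\le y^2$. Fix also $h=vn'-un$. Then $n'\rho'/(n\rho)=1+h/(un)$, so only $0<|h|\le4ux/H$ contribute.

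Next fix $0\le n_0<vq$ with $v\mid un_0+h$, and write $n=n_0+vqm$. Now $f(n)\overline{f(n')}$ is constant, of modulus at most $q$. The variable $m$ runs over an interval on which $m\asymp M=x/(vq)$. We have $M\ge T^{1/4}$, since $q^2\le T^{55/82}$. The weight $(nn')^{-1/2}\tilde\phi(\cdots)$ has supremum and total variation $O(y/x)$, because the argument of $\tilde\phi$ is monotone in $m$.

The oscillating factor is $e(g(m))$, where
\[
g(m)=\frac T{2\pi}\log\Bigl(1+\frac h{u(n_0+vqm)}\Bigr).
\]
For each $k\ge1$, the derivative $g^{(k)}(m)$ is $1+O_k(T^{-1/4})$ times the $k$th derivative of $Th/(2\pi uvqm)$. In particular $|g'|\asymp\Lambda=T|h|vq/(ux^2)$, and $y^{-6}\le\Lambda\le y^6|h|$. Since $(11/30,16/30)=BA^3B(0,1)$ is an exponent pair \cite[Chapter 3]{GK}, on any subinterval we have
\[
\sum_me(g(m))\ll\Lambda^{11/30}M^{16/30}+\Lambda^{-1}\ll y^6|h|^{11/30}x^{16/30}.
\]
We remove the weight by partial summation, and then sum over $n_0$, $h$, $x$, $\rho$ and $\rho'$. The off-diagonal terms total
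\[
\ll y^4\log T\cdot\max_x\ y^2q\cdot q\cdot\frac yx\cdot y^6x^{16/30}\Bigl(\frac{y^2x}H\Bigr)^{41/30}\ll y^{18}q^{49/20}T^{9/20}H^{-41/30}.
\]
As $H^{41/30}\ge q^{41/15}T^{9/20+\eps}$, this is $O(1/y)$. This proves \eqref{flat}, and completes the proof of Theorem \ref{key}.\qed

\section{Proof of Theorem \ref{examples}}\label{sec:ex}
In this section $q$ is prime and implied constants are absolute. We index everything by characters, and write $Z_\chi(t)=\omega_\chi e^{i\vartheta(t)}L(\frac12+it,\chi)$.

\begin{proof}[Proof of (a)]
Fix a smooth $w$ with $\mathbf 1_{[1/50,1/12]}\le w\le\mathbf 1_{[1/100,1/10]}$. Let $g$ be the function of period $q$ with $g(-n)=(-1)^{\mathfrak a}g(n)$ and
\[
g(n)=w(n/q)\,e\bigl(n^2/(2q)\bigr)\qquad(0\le n<q/2).
\]
Since $g(0)=0$, we can write $g=\sum\beta_\chi\chi$, summed over the characters of parity $\mathfrak a$. Poisson summation and integration by parts show that the coefficient of the principal character $\chi_0$ is $O(q^{-20})$.

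Let $q/100\le t\le q/50$ and $\tau=t/(2\pi q)$, so that $0.0015<\tau<0.0032$. As in \eqref{trunc},
\[
\sum_{\chi\ne\chi_0}\beta_\chi L(\tfrac12+it,\chi)=\sum_{n\le q^{10}}g(n)n^{-1/2-it}+O(1/q).
\]
Split the sum on the right into blocks $n=kq\pm m$ with $0<m<q/2$. By Poisson summation, such a block equals
\[
(\pm1)^{\mathfrak a}q^{1/2-it}\sum_{\nu\in\mathbb Z}\int\frac{w(x)}{\sqrt{k\pm x}}\,e\Bigl(q\Bigl(\frac{x^2}2-\tau\log(k\pm x)-\nu x\Bigr)\Bigr)dx.
\]
For $k\ge1$ we have $0.006\le x\mp\tau/(k\pm x)\le0.11$ on the support of $w$. There is thus no stationary point, and each such block is $O(q^{-20})$.

For $k=0$ we have $|x-\tau/x|<1/2$. So only $\nu=0$ has a stationary point. It lies at $x=\sqrt\tau$, where $w=1$ and $1+\tau/x^2=2$. By Stirling's formula,
\[
\vartheta(t)=\frac t2\log\frac{qt}{2\pi e}+\frac{(2\mathfrak a-1)\pi}8+O(1/t).
\]
The method of stationary phase then gives, uniformly in $t$,
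\[
e^{i\vartheta(t)}\sum_{\chi\ne\chi_0}\beta_\chi L(\tfrac12+it,\chi)=2^{-1/2}\tau^{-1/4}e^{i\pi(1+2\mathfrak a)/8}+o(1).
\]
Taking real parts, we find that $\sum_{\chi\ne\chi_0}\Re(\beta_\chi\overline{\omega_\chi})Z_\chi(t)>0$ on the whole interval. We take $c_\chi=\Re(\beta_\chi\overline{\omega_\chi})$ and omit the characters for which this vanishes.
\end{proof}

The constant in (b) is the one found by Dunnage \cite{Du} for random trigonometric polynomials, and we too choose the coefficients at random.

\begin{proof}[Proof of (b)]
Let $\cL=\log T$ and $\cL^{10}\le q\le2\cL^{10}$. We use all even non-principal characters modulo $q$, and write $\langle\cdot\rangle$ for the average over them. Integrals are over $[T,2T]$. Write
\[
Z_\chi=2\Re(\omega_\chi D_\chi)+R_\chi,\qquad D_\chi(t)=e^{i\vartheta(t)}\sum_{n\le\sqrt T}\chi(n)n^{-1/2-it}.
\]

\emph{Mean values.} The approximate functional equation \cite[Theorem 5.3]{IK} gives $R_\chi=2\Re(\omega_\chi e^{i\vartheta}\sum_na_n(t)\chi(n)n^{-1/2-it})$, where
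\[
a_n(t)=\frac1{2\pi i}\int_{(3)}\Bigl(\frac{\sqrt{q/\pi}}n\Bigr)^u\frac{\Gamma(\frac14+\frac{it+u}2)}{\Gamma(\frac14+\frac{it}2)}e^{u^2}\frac{du}u-\mathbf 1_{n\le\sqrt T}.
\]
Stirling's formula on the lines $\Re u=3$ and $\Re u=-1/4$ shows that, for $k=0,1,2$,
\[
T^ka_n^{(k)}(t)\ll\min\bigl\{(n/\sqrt T)^{1/4},\,1,\,(\sqrt{qT}/n)^3\bigr\}.
\]
We use the estimate $\int|\sum b_nn^{-it}|^2dt=\sum(T+O(n))|b_n|^2$ from \cite{MV}. When the coefficients depend on $t$, we first write $b_n(t)=b_n(T)+\int_T^tb_n'$ and apply Minkowski's inequality. This gives
\begin{equation}\label{R}
\int\bigl(R_\chi^2+R_\chi'^2\bigr)\ll T(\log q)^3,\qquad\int|D_\chi'|^2\sim T\sum_{n\le\sqrt T}\frac{(\cL/2-\log n)^2}n\sim\frac{T\cL^3}{24}.
\end{equation}
For $m,n\le\sqrt T$ we have $2\vartheta'-\log(mn)\ge1$, so integration by parts gives $\int(D_\chi')^2\ll\sqrt T\cL^2$. Therefore
\begin{equation}\label{Zprime}
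\int\langle Z_\chi'^2\rangle\sim T\cL^3/12.
\end{equation}

For $q\nmid mn$, orthogonality gives
\[
\langle\chi(m)\overline{\chi(n)}\rangle=\mathbf 1_{m\equiv\pm n\,(q)}+O(1/q),\qquad\langle\omega_\chi^2\chi(n)\rangle\ll q^{-1/2}.
\]
So in $\langle|D_\chi|^2\rangle$ the constant term is $\sim\cL/2$. For coprime $m\ne n$, the coefficient of $(m/n)^{-it}$ is $\ll\cL(\mathbf 1_{m\equiv\pm n\,(q)}+1/q)/\sqrt{mn}$. In $e^{-2i\vartheta}\langle\omega_\chi^2D_\chi^2\rangle$ the coefficient of $n^{-it}$ is $\ll d(n)/\sqrt{qn}$, where $d$ is the divisor function.

In both cases the squares of these coefficients sum to $O(\cL^4/q)$, and the frequencies are $1/T$-separated. Hence
\[
\bigl\langle(2\Re(\omega_\chi D_\chi))^2\bigr\rangle=(1+o(1))\cL+\Xi(t),\qquad\int\bigl(\Xi^2+\Xi'^2\bigr)\ll T\cL^6/q.
\]
Divide $[T,2T]$ into $\lfloor T\rfloor$ equal intervals. On each one, $\sup|g|^2\ll\int(|g|^2+|g'|^2)$ for any smooth $g$. By \eqref{R}, all but $O(T\cL^{-1/3})$ of them are \emph{good}, in the sense that $|\Xi|\le1$ and $\langle R_\chi^2\rangle\le\sqrt\cL$ throughout. On the good intervals $\langle Z_\chi^2\rangle\sim\cL$ uniformly.

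\emph{Choice of $F$.} Let the $c_\chi$ be independent standard Gaussians. On the good intervals the zeros of $\sum c_\chi Z_\chi$ are almost surely simple, by Bulinskaya's lemma. By the Kac--Rice formula their expected density is at most $\pi^{-1}(\langle Z_\chi'^2\rangle/\langle Z_\chi^2\rangle)^{1/2}$. (See \cite[Chapters 1 and 3]{AW} for both facts.) By \eqref{Zprime} and the Cauchy--Schwarz inequality, the expected number of zeros in good intervals is at most
\begin{equation}\label{KR}
(1+o(1))\frac{T\cL}{2\pi\sqrt3}.
\end{equation}
With probability $1-O(1/q)$ we have $|f(1)|\ge1/q$ and $\sum|c_\chi|\le q^2$, where $f(1)=\sum c_\chi\omega_\chi$. So we can fix non-zero coefficients for which these two bounds hold and the number of zeros in good intervals is at most \eqref{KR}.

For this $F$ we have $|F(s)/f(1)-1|\le1/2$ when $\Re s\ge10\log q$. Also $|F(s)/f(1)|\le T^{O(\log q)}$ when $\Re s\ll\log q$ and $\Im s\asymp T$. The usual proof of the Riemann--von Mangoldt formula, with Jensen's inequality on discs of radius $\asymp\log q$, then gives
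\[
N(t',F)-N(t,F)=\frac{\vartheta(t')-\vartheta(t)}\pi+O(\cL\log q)\qquad(T\le t\le t'\le2T).
\]
Thus $N(2T,F)-N(T,F)\sim T\cL/(2\pi)$. The intervals that are not good contain $O(T\cL^{2/3}\log q)=o(T\cL)$ zeros, and (b) follows.
\end{proof}

\end{document}
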